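\documentclass[10pt]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks
\newcommand{\nm}[1]{\left\|#1\right\|}
\newcommand{\lec}{\lesssim}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\sU}{\mathsf U}
\newcommand{\sP}{\mathsf P}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sE}{\mathsf E}
\newcommand{\sK}{\mathsf K}
\newcommand{\sm}{\mathsf m}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The lifespan of steep and overhanging water waves]{Dispersion and the $\varepsilon^{-8}$ lifespan of steep and overhanging water waves in 2D}
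\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Wu proved that a 2d gravity water wave of infinite depth exists for a time of order $\varepsilon^{-3}$ if its data have size $\varepsilon$ in the scaling invariant Sobolev norm and one derivative above it. Her theorem also requires a condition that makes the interface a graph, and a bound involving an energy below the scaling. We remove these two requirements and extend the lifespan to $\varepsilon^{-8}$. When only the scaling invariant norm is small, her $\varepsilon^{-5/2}$ becomes $\varepsilon^{-15/2}$. Both results follow from an estimate for data of any size: the lifespan is at least $cL^{-8}$, where $L$ is the homogeneous Sobolev norm $1/16$ of a derivative above the scaling, and $c$ depends only on scaling invariant quantities. The interface may overhang, and may wind any number of times.
\end{abstract}

\maketitle

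\section{Introduction}

Consider an inviscid, incompressible and irrotational fluid of density one, which fills a plane region $\Omega(t)$ of infinite depth below air of density zero. With gravity $-\mathbf k$ and no surface tension, the velocity $\mathbf v$ and the pressure $P$ satisfy
\begin{equation}\label{euler}
\begin{cases}
\mathbf v_t+(\mathbf v\cdot\nabla)\mathbf v=-\mathbf k-\nabla P,\quad \operatorname{div}\mathbf v=\operatorname{curl}\mathbf v=0&\text{in }\Omega(t),\\
P=0&\text{on }\partial\Omega(t),
\end{cases}
\end{equation}
and the interface $\partial\Omega(t)$ moves with the fluid. At infinity the fluid is at rest and the interface is horizontal.

Local well-posedness for large Sobolev data is due to Wu \cite{wu1}. The required regularity was lowered in \cite{abz,hit}, and for waves of small slope Ai, Ifrim \& Tataru \cite{ait} reached $1/4$ of a derivative above the scaling. Small and localized data give almost global solutions \cite{wu3}, and in fact global ones \cite{ip,ad}.

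Much less is known without localization. For Sobolev data of size $\varepsilon$, the absence of three-wave resonances gives the lifespan $\varepsilon^{-2}$, cf.\ \cite{hit}. The cancellation of four-wave interactions found by Dyachenko \& Zakharov \cite{dz} gives $\varepsilon^{-3}$, as was shown by Berti, Feola \& Pusateri \cite{bfp} on the circle and by Wu \cite{wu} on the line. Using Strichartz estimates on the line, Zheng \cite{zheng} obtained $\varepsilon^{-4}$, and Deng, Ionescu \& Pusateri \cite{dip} obtained $\varepsilon^{-6}$. These last two results concern data that are small in an inhomogeneous Sobolev space of high order, so the waves are nearly flat. Ifrim \& Tataru \cite{it2} conjectured the lifespan $\varepsilon^{-8}$ for conservative cubic dispersive flows in one dimension, and proved it for a class of Schr\"odinger equations. Ifrim, Pineau \& Tataru \cite{ipt} recently obtained global 3d water waves from small nonlocalized data. They identify this conjecture as the relevant one for \eqref{euler}, and leave the 2d problem to forthcoming work.

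Among these long time results, Wu's is the one that admits steep waves. Let $Z(\al,t)$ be the interface in the Riemann mapping variable, let $Z_t$ be the velocity on it, and put
\begin{equation}\label{Ls}
L_s(t)=\nm{1/Z_{,\al}(t)}_{\dot H^{1/2+s}}+\nm{\bar Z_t(t)}_{\dot H^{1+s}}.
\end{equation}
The norm $L_0$ is scaling invariant. Theorem 3.1 of \cite{wu} gives the lifespan $\varepsilon^{-3}$ if at $t=0$
\begin{equation}\label{wuhyp}
L_0+L_1\le\varepsilon,\qquad \nm{1/Z_{,\al}-1}_{L^\infty}<1,\qquad E_1E_3\le m_0^2 .
\end{equation}
The second condition forces the interface to be a graph. In the third, $E_1$ and $E_3$ are energies half a derivative below and above the scaling, and $m_0$ is a fixed threshold. Two questions arise. Are the last two conditions needed? And can dispersion be used for waves whose low frequencies are controlled only by $L_0$?

In this paper we show that the lifespan is at least
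\begin{equation}\label{life}
c\,L_{1/16}(0)^{-8},
\end{equation}
where $c$ depends only on upper bounds for $L_0(0)$ and $|Z_{,\al}(0)|^{\pm1}$. No smallness is assumed, and the inclination $\arg Z_{,\al}$ is unrestricted. In particular, the first condition in \eqref{wuhyp} yields the lifespan $\varepsilon^{-8}$ predicted in \cite{it2}. The precise statement is Theorem~\ref{main}. We do not prove global existence, and we do not claim that the exponent $8$ is optimal.

\subsection{The ideas of the proof and their relation to earlier work}
The general scheme is that of Ifrim \& Tataru \cite{it1,it2,it3}. One derives frequency localized conservation laws with quartic corrections, and deduces bilinear $L^2$ estimates from interaction Morawetz identities, here in the form of Planchon \& Vega \cite{pv}. These estimates are bootstrapped together with a frequency envelope \cite{tao}. Three further devices have counterparts in the 3d work \cite{ipt}: bilinear estimates averaged over translations, frequency cutoffs carried by the long waves, and Morawetz weights adapted to the transport. The index $1/16$ is the analogue of the index $-1/4$ in the a priori bounds of Koch \& Tataru \cite{kt} for the cubic Schr\"odinger equation.

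What is particular to steep waves is that one cannot expand about the flat state. At each point and each frequency we expand instead about the local values of the longer waves. The equations are polynomial in $1/Z_{,\al}$ and $\bar Z_t$, cf.\ \cite{zdv,hit}, so the expansion has bounded degree, and in each term the lowest frequency gains half a derivative. We localize frequencies with the operator $A_1|Z_{,\al}|^{-2}\partial_\al$ of \cite{wu1,wu}, whose commutator with the material derivative is quadratic. After this, a normal form in the sense of Shatah \cite{sh} is bounded. The Dyachenko--Zakharov cancellation is not needed, since waves in a nontrivial four-wave resonance have different group velocities.

\subsection{Outline of the paper}
The conservation laws are derived in \S\ref{structure}. The existence theorem is stated in \S\ref{statement} and proved in \S\ref{proof}. Appendix~\ref{app} contains the proof of one pointwise estimate.

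\subsection{Conventions}
We write $\al$ for the Riemann mapping variable, which is $\al'$ in \cite{wu}. We put $D=i\partial_\al$, and ``frequency'' refers to the spectrum of $D$. Thus functions holomorphic in the lower half plane have positive frequencies; $\mathbb P_H$ is the projection onto them. We write $L^pL^q$ for $L^p_tL^q_\al$.

The letter $\cM$ denotes convolution in $\al$ with an even probability density that is nonincreasing on $(0,\infty)$ and independent of $t$. The density may change from one occurrence to the next. A \emph{tree average} of $f_1,\dots,f_n\ge0$ is a function formed from them, using each once, by multiplications and operators $\cM$ in some order, or a convex combination of such functions. An example is $f_1\,\cM(f_2\,\cM f_3)$.

\section{The structure of the water wave equation at one frequency}\label{structure}

Let $Y=1/Z_{,\al}$ and $R=\bar Z_t$. The functions $Y-1$ and $R$ have positive frequencies. Let $D_t=\partial_t+b\partial_\al$ be the material derivative, let $\cT=iD_t$, and let
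\[
\cB(f,f')=\frac1{2\pi}\int\frac{(f(\al)-f(\beta))(f'(\al)-f'(\beta))}{(\al-\beta)^2}\,d\beta
=\tfrac12\big(f|D|f'+f'|D|f-|D|(ff')\big)
\]
for two functions $f$ and $f'$. Writing $A$ for $A_1$, the equations of \cite[(2.1) and Appendix B.1]{wu} are
\begin{equation}\label{ww}
\cT R=AY-1,\qquad \cT Y=|Y|^2DR+Y\sm,
\end{equation}
where
\begin{equation}\label{aux}
\begin{gathered}
A=1+\cB(R,\bar R),\qquad \sm=\cB(Y,\bar R)-\cB(R,\bar Y),\\
b=2\Re\mathbb P_H(\bar YR),\qquad Db=\bar YDR+YD\bar R+\sm .
\end{gathered}
\end{equation}
Hardy's inequality gives $0\le\cB(R,\bar R)\lec\nm{R_\al}_{L^2}^2$. The equations are invariant under
\begin{equation}\label{scaling}
(Y,R)\mapsto (Y,\lambda^{-1/2}R)(\lambda\al,\lambda^{1/2}t),
\end{equation}
which multiplies $L_s$ by $\lambda^s$.

We use a fine Littlewood--Paley decomposition $f_\mu=P_\mu f$. The \emph{labels} $\mu$ are the integer powers of $1.0001$, and $P_\mu$ has a real even symbol supported where $1.0001^{-1}\le|\xi|/\mu\le1.0001$. We put $P_{<\mu}=I-\sum_{\nu\ge\mu}P_\nu$. An \emph{atom} $U_\mu$ is one of the holomorphic functions $Y_\mu$, $\mu^{1/2}R_\mu$, or the conjugate of one. In estimates, $|U_\mu|^2$ stands for $|Y_\mu|^2+\mu|R_\mu|^2$.

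For holomorphic atoms and $\nu\le\mu/2$ we have $\cB(U_\mu,\bar U_\nu)=U_\mu\overline{DU_\nu}$. For comparable labels we use that the kernel of $|D|\chi(D/\mu)$, with $\chi\in C_c^\infty$, is $O(\mu^2\langle\mu y\rangle^{-2})$. In all cases
\begin{equation}\label{Bbound}
|\cB(U_\mu,\bar U_\nu)|\lec\min(\mu,\nu)\times\big(\text{a tree average of }|U_\mu|,|U_\nu|\big).
\end{equation}

The scaling only relabels the atoms. We therefore work at frequency one in this section. The corresponding objects \emph{at level $\lambda$} are obtained by rescaling.

\subsection{The background}
Fix a small $\eta>0$. Let $Y_\flat$, $R_\flat$, $b_\flat$ be the images of $Y$, $R$, $b$ under $P_{<\eta}$, and put
\[
A_\flat=1+\cB(R_\flat,\bar R_\flat),\qquad X=(Y_\flat,A_\flat),\qquad \fa=A_\flat|Y_\flat|^2,\qquad \cT_\flat=iD_t^\flat=i\partial_t+b_\flat D .
\]
We assume throughout that $Y$ and $L_0$ are bounded. Constants may depend on these bounds and on $\eta$, except that the constant in $O(\eta)$ does not depend on $\eta$. We use the majorants
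\begin{equation}\label{majorants}
\begin{gathered}
h_\mu(t)=\sum_\nu\min(1,\nu/\mu)^{1/2}\nm{U_\nu(t)}_{L^\infty},\qquad H_\mu=\sum_\nu\min(1,\nu/\mu)\,h_\nu^2,\qquad h=h_1,\\
\sU=\sum_{\mu\ge\eta^{1/2}}\langle\cdot\rangle^{-2}*|U_\mu|,\qquad
g=\sum_{\mu<\eta}\mu^{1/2}\big(\cM|U_\mu|^2+H_\mu^2\big).
\end{gathered}
\end{equation}
Clearly $\sU\lec h$ and $|\partial_\al X|\lec h+h^2$. The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lemA}
We have $|b-b_\flat|\lec h$ and $|\cT_\flat A_\flat|\lec g$.
\end{lemma}

\subsection{Expansion about the background}
A \emph{monomial} of degree $n$ is an $n$-linear Fourier multiplier applied to atoms $U_{\mu_1},\dots,U_{\mu_n}$. Its symbol may depend on the value of $X$ at the point where the monomial is evaluated. It has \emph{weight} $W$ if it is bounded pointwise by $W$ times a tree average of the $|U_{\mu_j}|$. Its \emph{total frequency} is the sum of the frequencies of its arguments, on the support of its symbol.

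We denote by $\cA_n^s$ the class of sums of monomials of bounded degree, at least $n$, with boundedly many monomials for each list of labels and with weights
\begin{equation}\label{weight}
W\lec\max(1,\mu_{\max})^s\min(1,\mu_{\min})^{1/2}.
\end{equation}
Observe that $\cA_n^s\cA_{n'}^{s'}\subset\cA_{n+n'}^{s+s'}$.

An \emph{elementary expression} is $N=k(X)\,\psi(D)(f_1\cdots f_n)$, where $k$ is smooth and each $f_j$, or its conjugate, has the form
\[
\mu^{-1}D\psi_j(D/\mu)Y\qquad\text{or}\qquad\mu^{-1/2}D\psi_j(D/\mu)R .
\]
Here $\psi,\psi_j\in C_c^\infty(\mathbb R)$ and $\mu=1$. If $n=2$ and the $\psi_j$ vanish near $0$, we also allow a sum over all labels $\mu\ge1$, with $k,\psi,\psi_j$ in bounded sets. In either case $N\in\cA_n^0$.

Let $N^\Omega$ be the value of $i\partial_tN$ computed with $X$ frozen and with the linear equations
\begin{equation}\label{frozen}
i\partial_tR=A_\flat Y,\qquad i\partial_tY=|Y_\flat|^2DR.
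\end{equation}
Let $N^\Xi$ be the value of $\fa DN$ computed with $X$ frozen.

\begin{lemma}\label{expand}
1. For an elementary expression $N$ of degree $n$,
\begin{equation}\label{TN}
\cT_\flat N=N^\Omega+N'+(\partial_{A_\flat}N)\,\cT_\flat A_\flat,\qquad \fa DN=N^\Xi+N'',
\end{equation}
where $N'\in\cA_{n+1}^{1/2}$ and $N''\in\cA_{n+1}^0$ have total frequencies within $O(\eta)$ of $\operatorname{supp}\psi$.

2. The functions $\cT_\flat Y_\flat$ and $Db_\flat$ belong to $\cA_1^{1/2}$ and have total frequencies $O(\eta)$. Their parts of degree one are $|Y_\flat|^2DR_\flat$ and $\bar Y_\flat DR_\flat+Y_\flat D\bar R_\flat$.

3. All multipliers in these expansions are smooth, except for the operator $|D|$ inside factors $\cB(U_\mu,\bar U_\nu)$.
\end{lemma}

\begin{proof}
Fix the point $\al$ of evaluation and treat $X(\al)$ as a constant. Say that a function of $\beta$ is \emph{of class $s$} if it has an expansion as in the definition of $\cA_1^s$, with the tree averages evaluated at $\beta$ and an extra factor $\langle\al-\beta\rangle^C$ allowed in the weights. Classes add under multiplication. They are preserved by convolution with kernels that have bounded mass and decay rapidly at a scale $\mu^{-1}\le1$. At $\beta=\al$, a function of class $s$ gives an element of $\cA_1^s$.

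The function $DR$ is of class $1/2$, and so is $\sm$, by \eqref{Bbound}. If $f$ has frequencies $O(\mu)$ with $\mu\le1$, then
\[
|f(\beta)-f(\al)|\lec\mu\langle\al-\beta\rangle^3\cM|f|(\beta).
\]
Apply this to the terms of $Y_\flat$ and $A_\flat$. Each remaining term of $Y$ and $A$ contains an atom with label at least $\eta$. Using \eqref{Bbound} again, we see that $Y-Y_\flat(\al)$ and $A-A_\flat(\al)$ are of class $0$. Substituting in \eqref{ww} and \eqref{aux} shows that $\cT Y$ and $Db$ are of class $1/2$, and that $\cT R$ is a constant plus a function of class $0$. Up to constants, the parts of degree one of $\cT R$ and $\cT Y$ are given by \eqref{frozen}.

Let $S$ be a smooth multiplier at scale $\mu\ge1$, with kernel $K$. Then
\begin{equation}\label{comm}
\begin{aligned}
[bD,S]f(\beta)&=\int K(y)\big(b(\beta)-b(\beta-y)\big)Df(\beta-y)\,dy\\
&=i\int\partial_y\big[K(y)\big(b(\beta)-b(\beta-y)\big)\big]f(\beta-y)\,dy .
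\end{aligned}
\end{equation}
Write the difference of $b$ as an integral of $b_\al$. The first line is then bounded by $\mu^{-1}$ times a tree average of $|Db|,|Df|$, and the second by a tree average of $|Db|,|f|$, with rapidly decaying kernels. Use the first line for the pieces of $Y$ and $\mu^{1/2}R$ with labels at most $\mu$, and the second for the other pieces. It follows that the commutator term in $\cT f_j$ is of class $1/2$ and of degree at least two.

The other term in $\cT f_j$ is $S\cT Y$ or $\mu^{1/2}S\cT R$, where $S=\mu^{-1}D\psi_j(D/\mu)$ annihilates constants. When $\mu>1$, the second factor of $N$ has label comparable to $\mu$. So $\mu^{1/2}$ is allowed by \eqref{weight}, and each list of labels arises from boundedly many $\mu$. Hence $\cT f$ is of class $1/2$ for $f=f_1\cdots f_n$.

Finally, with $S=\psi(D)$ and $b_\sharp=b-b_\flat$,
\begin{equation}\label{outer}
\cT_\flat Sf=S\cT f-DS(b_\sharp f)+S(fDb_\sharp)+[b_\flat D,S]f .
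\end{equation}
The function $b_\sharp$ is the convolution of $Db$ with a bounded, rapidly decaying kernel. By this and the second line of \eqref{comm}, the last three terms are of class $1/2$ and have higher degree than $f$. Formula \eqref{outer} also applies to $S=P_{<\eta}$ and $f=Y-Y_\flat(\al)$, which gives the expansion of $\cT_\flat Y_\flat$. The chain rule for $k(X)$, together with $DX\in\cA_1^0$, now gives \eqref{TN}.

In every term, the atoms on which the outer multiplier does not act have total frequency $O(\eta)$. This proves the claims about frequencies. Part 3 can be read off from the formulas.
\end{proof}

\subsection{Removing the quadratic terms}
For the rest of \S\ref{structure} we assume that $h\le1$, and that $X$ takes values in a compact set $\mathcal K$ on which $Y_\flat\ne0$. We take $\eta$ small in terms of $\mathcal K$.

With $X$ frozen, let $\om=\pm(\fa D)^{1/2}$ and
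\[
w_\pm=\tfrac12\bar Y_\flat\big(R+A_\flat\om^{-1}Y\big),\qquad\text{so that}\quad
\bar Y_\flat R=\sum_\pm w_\pm,\quad A_\flat\bar Y_\flat Y=\sum_\pm\om w_\pm
\]
at nonzero frequencies. We regard $(w_+,w_-)$ as one function $w$, indexed by $\om\in\mathbb R\setminus\{0\}$. Then \eqref{frozen} reads $i\partial_tw=\om w$. A multilinear expression has a symbol $m(X;\om_1,\dots,\om_n)$ for each pattern of factors $w$ and $\bar w$. Passing from $N$ to $N^\Omega$ or $N^\Xi$ multiplies the symbol by
\[
\Omega=\sum\pm\om_j\qquad\text{or}\qquad\Xi=\sum\pm\om_j^2,
\]
with minus signs at the conjugated factors.

We call an expression \emph{reversible} if these symbols are real and depend on $X$ only through $|Y_\flat|$ and $A_\flat$. Equations \eqref{ww} and \eqref{aux} have real coefficients. They are also equivariant under $(Y,R)\mapsto e^{i\phi}(Y,R)$, apart from the constant $-1$, which plays no role in Lemma~\ref{expand}. Therefore the expansions \eqref{TN} preserve reversibility. So do products and conjugation.

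Choose $\Lambda$ so that $2\Lambda^{-1}\le\fa^{1/2}\le\Lambda/2$ on $\mathcal K$. A \emph{window} is an interval $I$ with center $\om_I$, where $\Lambda^{-1}\le|\om_I|\le\Lambda$, and with length $|I|=\eta|\om_I|$. For real $a\in C_c^\infty(I)$, let $w[a]$ be the linear expression with symbol $a(\om)$. Put $\nm a=\max_{j\le N_0}|I|^j\|a^{(j)}\|_{L^\infty}$, where $N_0$ is a large absolute constant. All estimates below use only finitely many derivatives of $a$, and are uniform for $\nm a\le1$.

A smooth symbol with compact support in $(\mathbb R\setminus\{0\})^n$ can be separated by a partition of unity and a real Fourier series. Doing this in the frequencies writes it as a rapidly convergent sum of elementary expressions. After localizing $X$, the outer multipliers can be taken supported within $O(\eta)$ of the set of total frequencies. Doing it in the $\om_j$, when $\Lambda^{-1}\le|\om_j|\le\Lambda$ on the support, writes it as a rapidly convergent sum of products of functions $w[a]$ and $\overline{w[a]}$, with coefficients depending on $X$. In particular, a holomorphic atom with label $1$ is
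\begin{equation}\label{rep}
U_1=\sum_{I,l}k_{I,l}(X)\,w[a_{I,l}],\qquad \nm{a_{I,l}}\le1,\qquad \sum_{I,l}\sup|k_{I,l}|\lec1,
\end{equation}
where $k_{I,l}(X)=0$ unless $|\om_I^2/\fa-1|\le2\cdot10^{-4}$.

\begin{proposition}\label{nf}
Let $I$ be a window and let $a\in C_c^\infty(I)$ be real. There are reversible $u^{(2)},v^{(2)}\in\cA_2^0$ such that $u=w[a]+u^{(2)}$ and $v=w[\om a]+v^{(2)}$ satisfy
\begin{equation}\label{uv}
\cT_\flat u=v+F,\qquad\cT_\flat v=\fa Du+G .
\end{equation}
Each of $F$, $G$ is a reversible element of $\cA_3^{1/2}$ plus $O(g\sU)$, and $Du\in\cA_1^0$. All monomials of $u,v,Du,F,G$ have total frequency $\om_I^2/\fa+O(\eta)$. Moreover
\begin{equation}\label{ubound}
|u|+|v|+|Du|\lec\sU,\qquad|u^{(2)}|+|v^{(2)}|\lec h\sU .
\end{equation}
\end{proposition}

\begin{proof}
Let $f[a]$ and $f^*$ be the parts of degree two of $\cT_\flat w[a]$ and $\fa Dw[a]$. Define the symbols of $u^{(2)}$ and $v^{(2)}$ by
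\begin{equation}\label{homol}
(\Xi-\Omega^2)u^{(2)}=\Omega f[a]+f[\om a]-f^*,\qquad v^{(2)}=\Omega u^{(2)}+f[a].
\end{equation}
These equations say that the terms of degree two cancel in \eqref{uv}. By Lemmas~\ref{lemA} and~\ref{expand}, it suffices to show that $u^{(2)}$ and $v^{(2)}$ are rapidly convergent sums of elementary expressions. Then \eqref{ubound} follows as well, because one factor in each term has label at least $\eta^{1/2}$ and the other can be put in $L^\infty$.

On the supports of the symbols we have $\Xi=\om_I^2+O(\eta)>0$. So only the patterns $ww$ and $w\bar w$ occur, and for these
\[
\Xi-\Omega^2=-2\om_1\om_2\qquad\text{and}\qquad\Xi-\Omega^2=2\om_2(\om_1-\om_2)
\]
respectively. Neither vanishes. In a term of degree two, $|D|$ acts on the total frequency, which is away from zero. Hence $u^{(2)}$ and $v^{(2)}$ have smooth symbols, and only two noncompact regions have to be examined.

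\emph{Both frequencies are comparable to $\mu\gg1$.} The pattern is $w\bar w$. The linear part of $b$ is $\bar Y_\flat R+Y_\flat\bar R$, and $\cB$ has the symbol $\min(\xi_1,\xi_2)$. So the relevant quadratic parts of $i\partial_tR$ and $i\partial_tY$ are
\[
-Y_\flat D(R\bar R)\qquad\text{and}\qquad Y_\flat D(R\bar Y-Y\bar R).
\]
Thus, in terms of atoms, $f[a]$ has a symbol that is bounded, with its derivatives, as a function of $\xi_1-\xi_2$ and $\xi_2/\mu$. Also $f^*=0$ here. If $\om_1\om_2>0$, then $\Omega=\Xi/(\om_1+\om_2)$ and $\Xi-\Omega^2=2\om_2\Xi/(\om_1+\om_2)\sim1$. If $\om_1\om_2<0$, then $|\Omega|\sim\mu^{1/2}$ and $|\Xi-\Omega^2|\sim\mu$. In both cases \eqref{homol} preserves these symbol bounds. A Fourier series in $\xi_1-\xi_2$ and $\xi_2/\mu$ gives the required form.

\emph{One frequency is much smaller than $\eta$.} Let $\om'$ belong to this factor and $\om''$ to the other. By the proof of Lemma~\ref{expand}, the low factor enters $f[a]$ only through smooth multipliers applied to $DR$, $DY$ or their conjugates. It enters $f^*$ only through $DY$ or its conjugate. So the symbols are smooth across $\om'=0$, with $DR$ contributing $O(\om'^2)$ and $DY$ contributing $O(\om'^3)$.

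To find the coefficient of $\om'^2$, we ignore the low frequency $DY$ and treat the low frequency part $\Gamma$ of $\bar Y_\flat DR$ as a constant. To this order
\[
Db_\flat=\Gamma-\bar\Gamma,\qquad\cT_\flat Y_\flat=\Gamma Y_\flat,\qquad\cT_\flat\bar Y_\flat=-\bar\Gamma\bar Y_\flat ,
\]
so $\cT_\flat$ commutes with $\fa D$ and with functions of it. At frequencies near $\om_I^2/\fa$,
\[
\cT_\flat R=A_\flat Y+(\bar\Gamma-\Gamma)R,\qquad\cT_\flat Y=|Y_\flat|^2DR+(\bar\Gamma+\Gamma)Y .
\]
Here the terms with $\bar\Gamma$ come from $A$ and $\sm$, and those with $\Gamma$ come from $b_\sharp DR$ and $|Y|^2DR$. It follows that $\cT_\flat w_\pm=\om w_\pm-\Gamma w_\mp$.

Hence the symbol of $f[a]$ is $-\fa^{-1}\om'^2a(-\om'')+O(\om'^3)$ in the pattern $ww$, and $O(\om'^3)$ in the pattern $w\bar w$. The terms of order $\om'^2$ therefore cancel in $\Omega f[a]+f[\om a]$. The divisor vanishes only to first order at $\om'=0$, so $u^{(2)}$ and $v^{(2)}$ are smooth and $O(\om'^2)$. Splitting into even and odd parts, we can write each as $\om'^2m_1(\om'^2)+\om'^3m_2(\om'^2)$ with $m_1,m_2$ smooth. These are smooth multipliers applied to $DR$ and $DY$, as required.
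\end{proof}

\subsection{The conservation laws}
A monomial with labels $\mu_1\ge\dots\ge\mu_n$ is \emph{balanced} if $\mu_1\ge\eta^{1/2}$ and its total frequency is at most $10^{-3}\mu_1$ in absolute value. A nonzero balanced monomial has $\mu_2\sim\mu_1$. If $n=5$ it also has $\mu_1\ge1.01\mu_5$, because five nearly equal numbers cannot cancel. A balanced monomial of degree four is \emph{exceptional} if $\mu_1<1.01\mu_3$ or $\mu_2<1.01\mu_4$.

A \emph{pair} is a product $B=\psi(D/\mu)U_\mu\cdot\overline{\tilde\psi(D/\mu)U_\nu}$, where the atoms are holomorphic, $1.1^{-1}\le\mu/\nu\le1.1$, and $\psi,\tilde\psi$ are real and smooth. There will be two kinds of errors.
\begin{itemize}
\item A \emph{regular term} is an element of $\cA_4^{1/2}$ whose monomials are balanced and not exceptional, plus $O(g\sU^2)$.
\item A \emph{singular term} is a rapidly convergent sum of expressions
\begin{equation}\label{sing}
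k(X)\,B_2\,|D|\chi(D)B_1 .
\end{equation}
Here $k$ and $\chi\in C_c^\infty$ are real and smooth, and $B_1=U_\mu\bar U_\nu$ and $B_2$ are pairs whose labels lie between $\eta^{1/2}$ and a constant.
\end{itemize}

Let $\gamma=Db_\flat-\fa^{-1}\cT_\flat\fa$, so that $[\cT_\flat,\fa D]=-\gamma\fa D$. By part 2 of Lemma~\ref{expand}, its terms of degree one cancel. Thus $\gamma$ is a reversible element of $\cA_2^{1/2}$ of total frequency $O(\eta)$, plus $O(g)$.

With $u,v$ as in Proposition~\ref{nf}, let $Q$ stand for any of the products $F\bar z$, $G\bar z$, $\gamma z\bar z'$ with $z,z'\in\{u,v,\fa Du\}$, or their conjugates. Define the real functions $p,q,e$ by
\[
p+iq=v\bar u,\qquad e=|v|^2+\fa\Re(\bar uDu).
\]

\begin{theorem}\label{laws}
1. Each $Q$ is the sum of a regular term, a singular term and $O(\sU^4)$.

2. There are real functions
\begin{gather*}
\sP=p/\fa+O(\sU^4),\qquad\sJ=\tfrac12|u|^2+O(\sU^4),\\
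\sE=e/\fa+O(\sU^4),\qquad\sK=p+\Re(F\bar u)+O(\sU^4)
\end{gather*}
such that
\begin{equation}\label{cons}
\partial_t\sP+\partial_\al(b_\flat\sP-\sJ)=r,\qquad\partial_t\sE+\partial_\al(b_\flat\sE-\sK)=\tilde r,
\end{equation}
where each of $r$, $\tilde r$ is a regular term plus the imaginary part of a singular term.
\end{theorem}

\begin{proof}
Up to $O(g\sU^2)$, $Q$ is a reversible element of $\cA_4^{1/2}$ of total frequency $O(\eta)$, and its monomials are balanced. In an exceptional monomial three labels agree to within one percent. Balance then leaves two possibilities:
\begin{itemize}
\item[(i)] all four labels agree to within five percent, and the pattern is $w\bar ww\bar w$;
\item[(ii)] the fourth label is within five percent of three times the others.
\end{itemize}
One factor is the linear part of $u$, $v$ or $\fa Du$, so all four labels are comparable to $\om_I^2/\fa$. By Lemma~\ref{expand}, the symbol is smooth except for at most one factor $|D|(U_\mu\bar U_\nu)$.

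Split $|D|$ smoothly into a part supported in $|\xi|\le\eta$ and a smooth part. With the first part, the other two factors must have opposite conjugations and nearly equal frequencies. A real Fourier series then gives \eqref{sing}, with $k$ real by reversibility. The rest of the exceptional monomials form a reversible expression $Q_0$ whose symbol is smooth and compactly supported. Since $Q_0=O(\sU^4)$, this proves part 1.

We claim that the symbol of $\Im Q_0$ can be written as $\Omega m_1+\Xi m_2$, with $m_1,m_2$ smooth. In case (ii) we have $\Omega\ne0$, since $\sqrt3$ is at distance more than $0.7$ from every odd integer. In case (i), symmetrize the real symbol $m$ of $Q_0$ in $\om_1,\om_3$ and in $\om_2,\om_4$. The symbol of $\Im Q_0$ is
\[
\tfrac1{2i}\big(m(\om_1,\om_2,\om_3,\om_4)-m(\om_2,\om_1,\om_4,\om_3)\big).
\]
On the hyperplane $\Omega=0$ it vanishes where $\om_1=\om_2$ and where $\om_1=\om_4$. On the same hyperplane $\Xi=2(\om_1-\om_2)(\om_1-\om_4)$. The claim follows from Taylor's formula. We may cut off $m_1,m_2$ outside an $\eta$-neighborhood of the support of the symbol.

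By the claim and Lemma~\ref{expand}, there are real quartic expressions $N_1,N_2=O(\sU^4)$ with
\begin{equation}\label{Q0}
\fa^{-1}\Im Q_0=\partial_tN_1+\partial_\al(b_\flat N_1+N_2)+\text{a regular term}.
\end{equation}
Indeed the errors are $O(g\sU^4)$, or balanced elements of $\cA_5^{1/2}$.

A direct computation from \eqref{uv} gives
\begin{align*}
D_t^\flat p&=\tfrac12\fa\,\partial_\al|u|^2+\Im(G\bar u-v\bar F),\\
D_t^\flat e&=\fa\,\partial_\al\big(p+\Re(F\bar u)\big)+\Im\big(2G\bar v-2\fa\bar FDu-\gamma\fa\bar uDu\big).
\end{align*}
Also, for any real $f$,
\begin{equation}\label{divform}
\partial_t(f/\fa)+\partial_\al(b_\flat f/\fa)=\fa^{-1}\big(D_t^\flat f+\Im(\gamma f)\big).
\end{equation}
So \eqref{cons} holds for the uncorrected densities and fluxes, with right hand sides that are real combinations of terms $\fa^{-1}\Im Q$. We correct them by \eqref{Q0}.
\end{proof}

\section{The long time existence of steep and overhanging water waves}\label{statement}

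We take the data in the same spaces as \cite{wu}: for some $J\ge2$,
\begin{equation}\label{class}
\big(\bar Z_t,\,1/Z_{,\al}-1\big)(0)\in(\dot H^{1/2}\cap\dot H^J)\times H^{J-1/2}.
\end{equation}
This assumption is only qualitative. Recall the norms $L_s$ from \eqref{Ls}.

\begin{theorem}\label{main}
For every $M\ge1$ there are constants $c,C>0$ with the following property. Assume that the data satisfy \eqref{class} and
\begin{equation}\label{hyp}
M^{-1}\le|Z_{,\al}(\cdot,0)|\le M,\qquad L_0(0)\le M .
\end{equation}

1. The water wave equation \eqref{ww}--\eqref{aux} has a unique solution, as regular as the data, on $[0,T]$ with
\[
T=c\,L_{1/16}(0)^{-8}.
\]
On this interval $L_s(t)\le CL_s(0)$ for all $0\le s\le1$, and $1/Z_{,\al}$ changes by at most $1/(10M)$ along each particle path. If $|Z(\al)-Z(\beta)|\ge M^{-1}|\al-\beta|$ for all $\al,\beta$ at $t=0$, then the same holds on $[0,T]$ with $3M$ in place of $M$. In that case the interface does not intersect itself, and we have a classical solution of \eqref{euler}.

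2. In particular, $T\ge c\,\varepsilon^{-8}$ if $L_0(0)+L_1(0)\le\varepsilon$. If only $L_0(0)\le\varepsilon$, then
\[
T\ge c\,L_{J-1}(0)^{-\frac1{2J-2}}\,\varepsilon^{-8+\frac1{2J-2}},
\]
which is of order $\varepsilon^{-15/2}$ for $J=2$.
\end{theorem}

\begin{remark}
Part 2 follows from part 1 and the interpolation inequality $L_{1/16}\le L_0^{1-\vartheta}L_{J-1}^{\vartheta}$, where $\vartheta=1/(16J-16)$. It replaces $3$ by $8$ in the exponents of Theorem 3.1 and Remark 3.3 of \cite{wu}. The data treated there satisfy $\nm{1/Z_{,\al}-1}_{L^\infty}\le1-1/M$ for a fixed $M\ge2$. For small $\varepsilon$ they therefore satisfy \eqref{hyp}, and also the chord-arc condition, since $\Re Z_{,\al}\ge1/2$.
\end{remark}

\begin{remark}
If $L_0(0)$ is small in terms of $M$, the chord-arc condition holds automatically with the constant $2M$. Indeed $Z_{,\al}$ is then small in $BMO$, so its mean over any interval is close to one of its values.

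Such data can wind any number of times. Fix $\kappa>0$, and let $Z_t=0$ and
\[
Z_{,\al}=\exp\Big(\frac{i\kappa}{\log\ell}\,\log\frac{\al-i\ell^2}{\al-i\ell}\Big).
\]
The inclination is $0$ at infinity and $\kappa$ at $\al=0$. As $\ell\to\infty$, we have $|Z_{,\al}|\to1$ uniformly and $L_0+L_1=O((\log\ell)^{-1/2})$. By the theorem, the inclination at each particle changes by less than $\pi/6$ up to time $T$.
\end{remark}

\begin{remark}
Part 1 is also a continuation criterion for large solutions. If a solution breaks down at a time $T^*$ while $L_0$ and $|Z_{,\al}|^{\pm1}$ stay bounded, then $L_{1/16}(t)\gtrsim(T^*-t)^{-1/8}$. We make no claim of well-posedness for data that have only this regularity.
\end{remark}

\section{The proof of Theorem~\ref{main}}\label{proof}

\subsection{Reduction to an a priori estimate}
We use the local theory in the form recalled in \cite[\S4.2]{wu}; see \cite{agr}, and also \cite[Theorem 1]{hit}. Data as in \eqref{class} with bounded $Z_{,\al}$ give a unique local solution. It persists, with the regularity of the data, as long as $L_0$, $L_1$ and $|Z_{,\al}|^{\pm1}$ remain bounded.

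\begin{proposition}\label{apriori}
For every $M\ge1$ there are $C,\delta_0>0$ such that the following holds for $0<\delta\le\delta_0$. Consider a solution on $[0,T]$, with $T\le\delta^2$, whose data satisfy \eqref{class}, \eqref{hyp} and $L_{1/16}(0)\le\delta^2$. Then $L_s(t)\le CL_s(0)$ for $0\le s\le1$. Moreover $Y$ varies by at most $C\delta$ along each particle path, and on each $\al$-interval of length one.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix $\delta$ small in terms of $M$. Unless the solution is trivial, we can use \eqref{scaling} to arrange $L_{1/16}(0)=\delta^2$. The proposition and the local theory give the solution and its bounds up to time $\delta^2$. In the original variables this time is $\delta^{18}L_{1/16}(0)^{-8}$.

It remains to check the chord-arc condition, which we do in the rescaled variables. For $|\al-\beta|\le1$ it holds because $Z_{,\al}$ is nearly constant between $\al$ and $\beta$. For $|\al-\beta|\ge1$ we use that $b_\al$ and $R_\al$ are bounded in $L^2$; see \eqref{L2} below. Following the two particles back to $t=0$ therefore changes $\al-\beta$ and $Z(\al)-Z(\beta)$ by $O(\delta^2|\al-\beta|^{1/2})$, and the claim follows.
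\end{proof}

\subsection{The bootstrap assumptions}
Let $0<\tau\le\delta^2$, and define
\[
c_\lambda=\sup_\mu\min\Big\{\Big(\frac\lambda\mu\Big)^{\frac1{32}},\Big(\frac\mu\lambda\Big)^{2}\Big\}\mu^{\frac12}\nm{U_\mu(0)}_{L^2}+\tau\min\{\lambda^{\frac1{32}},\lambda^{-\frac12}\},\qquad
d_\lambda=\delta^{-1}\lambda^{\frac1{16}}c_\lambda .
\]
Then $c_\mu\sim c_\lambda$ for $\mu\sim\lambda$, and
\begin{equation}\label{env}
c_\mu\le(\mu/\lambda)^{1/32}c_\lambda\quad(\mu\ge\lambda),\qquad\sum c_\mu^2\lec1,\qquad\sum d_\mu^2\lec\delta^2 .
\end{equation}
For $\tau=0$ we also have $\sum\mu^{2s}c_\mu^2\lec L_s(0)^2$ for $0\le s\le1$.

Let $C_0$ be an absolute constant such that $4C_0^{-1}L_0^2\le\sum\mu\nm{U_\mu}_{L^2}^2\le C_0L_0^2$. We assume on $[0,T]$ that
\begin{gather}
(2M)^{-1}\le|Y|\le2M,\qquad L_0\le C_0M,\label{B0}\\
\nm{U_\mu}_{L^\infty L^2}\le C_1\mu^{-1/2}c_\mu,\label{B1}\\
\frac1{2\rho}\int_{-\rho}^\rho\nm{U_\lambda\,U_\mu(\cdot-y)}_{L^2L^2}^2dy\le\lambda^{-1}c_\lambda^2\,\mu^{-1/2}d_\mu^2\qquad(\lambda\ge1.01\mu,\ \rho>0),\label{B2}\\
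\nm{\partial_\al(U_\mu\bar U_\nu)}_{L^2L^2}\le\mu^{1/4}c_\mu d_\mu\qquad(U_\mu\bar U_\nu\text{ a pair}).\label{B3}
\end{gather}
We will improve the constant in each of these bounds.

This suffices. Indeed, the local theory gives $\mu^{1/2}\nm{U_\mu}_{L^2}=O(\min(\mu^{1/2},\mu^{-1}))$ on compact time intervals. Since $\tau>0$, the best constants in \eqref{B1}--\eqref{B3} therefore depend continuously on $T$, and a continuity argument applies. Letting $\tau\to0$ in \eqref{B1} then gives $L_s(t)\lec L_s(0)$.

The constants are chosen in the following order. First, \eqref{B0} determines a compact set $\mathcal K$, given by $(3M)^{-1}\le|Y_\flat|\le3M$ and $1\le A_\flat\le C(M)$. Then we choose $\eta$ small, $C_1$ large, and finally $\delta$ small. Implicit constants may depend on $M,\eta,C_1$, but not on $\delta$ or $\tau$.

Apply the inequality $\nm f_{L^\infty}^3\lec\nm{\partial_\al f}_{L^2}^2\nm f_{L^1}$ to $f=|U_\mu|^2$. By \eqref{B1} and \eqref{B3},
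\[
\nm{U_\mu}_{L^6L^\infty}^6\lec\mu^{-1/2}c_\mu^4d_\mu^2\le\mu^{-3/4}d_\mu^6 .
\]
Since $T\le1$, this gives
\begin{equation}\label{str}
\nm{U_\mu}_{L^4L^\infty}\lec\mu^{-1/8}d_\mu .
\end{equation}
The exponent $1/16$ was chosen for the sake of this estimate. The bounds \eqref{env}--\eqref{str} are scaling invariant if the sequences $c$ and $d$ are relabeled along with the atoms.

Let $X^\lambda$ be the background at level $\lambda\ge1$. Since $\nm{U_\mu}_{L^\infty}\lec c_\mu\lec\delta^2\mu^{-1/16}$, we have $h_\lambda\le h_1\lec\delta^2$. Hence $X^\lambda=(Y,A)+O(\delta^2)$ and $\partial_\al X^1=O(\delta^2)$. It follows that
\begin{equation}\label{close}
|X^\lambda(\al)-(Y,A)(\beta)|\lec\delta^2\qquad(\lambda\ge1,\ |\al-\beta|\lec1).
\end{equation}
Thus all of \S\ref{structure} applies at the levels $\lambda\ge1$. Also, $Y$ varies by $O(\delta^2)$ on unit intervals.

When we work at a level $\lambda\ge1$, we rescale it to $1$ and write $c,d$ for $c_\lambda,d_\lambda$. The time interval then has length at most $\lambda^{1/2}$, and $\lambda^{1/16}c=\delta d$. In particular $c\le\delta d$. From \eqref{env}, \eqref{B1} and \eqref{str},
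\begin{equation}\label{Ubounds}
\nm\sU_{L^\infty L^2}+\nm\sU_{L^\infty L^\infty}\lec c,\qquad\nm\sU_{L^4L^\infty}\lec d\lec\delta,\qquad\nm h_{L^4}+\nm h_{L^\infty}\lec\delta .
\end{equation}

\subsection{The proof of Proposition~\ref{apriori}}\

\smallskip
{\sf Step 1. The cases that need no dispersion.} Let $\mu\le1$. H\"older's and Bernstein's inequalities and $T\le1$ give \eqref{B2} with an extra factor $C\delta^2$. They also give, for any pair $B$ with label $\mu$,
\begin{equation}\label{pair}
\mu^{-1}\nm{\partial_\al B}_{L^2L^2}+\nm{\Im B}_{L^2L^2}\lec\delta\mu^{-3/4}c_\mu d_\mu .
\end{equation}
If $\mu\ge1$ and $\rho\ge\mu^{-1/2}$, the left side of \eqref{B2} is at most $\rho^{-1}\nm{U_\lambda}_{L^\infty L^2}^2\nm{U_\mu}_{L^\infty L^2}^2$. This again gives the extra factor $C\delta^2$.

Next we improve \eqref{B1} for $\mu\le1$. Rescale $\mu$ to $1$. For each holomorphic atom,
\[
\frac d{dt}\int|U_1|^2=\int2\Im(\bar U_1\cT_\flat U_1)+\partial_\al b_\flat\,|U_1|^2 .
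\]
Lemma~\ref{expand} does not require $Y_\flat\ne0$, and it shows that the integrand is a balanced element of $\cA_2^{1/2}$. In each monomial put the two highest factors in $L^2$ and the others in $L^\infty$. The result is $O(\mu_1^{-1/2}c_{\mu_1}^2\min(1,\mu_n)^{1/2})$, and by \eqref{env} the sum over all labels is $O(c_1^2)$. Scaling back,
\begin{equation}\label{low}
\mu\nm{U_\mu(t)}_{L^2}^2\le\mu\nm{U_\mu(0)}_{L^2}^2+C\delta^2\mu^{1/2}c_\mu^2\qquad(\mu\le1).
\end{equation}
Since $\sum_{\mu\ge1}c_\mu^2\lec\delta^4$, this also improves the bound for $L_0$ in \eqref{B0}.

Finally, $|\cB(Y,\bar R)|^2\le\cB(Y,\bar Y)\cB(R,\bar R)$ gives $\nm\sm_{L^2}\lec L_0^2$. Therefore
\begin{equation}\label{L2}
\nm{b_\al}_{L^2}+\nm{\cT Y}_{L^2}\lec1 .
\end{equation}
By Bernstein's inequality and the second line of \eqref{comm}, $\cT P_{<\eta}Y$ is bounded. Together with \eqref{close}, this shows that $Y$ changes by $O(\delta^2)$ along particle paths. So \eqref{B0} is improved.

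In the remaining steps all levels are at least $1$ before rescaling.

\smallskip
{\sf Step 2. The size of the errors.} We claim that
\begin{equation}\label{errors}
\nm{\text{regular term}}_{L^1L^1}\lec\delta^2c^2,\qquad\nm{\text{singular term}}_{L^1L^1}\lec\delta^2d^4 .
\end{equation}

Up to convex combinations, a tree average has the form $\mathbb E\prod f_j(\al-y_j)$, where each difference $y_i-y_j$ is a sum of independent symmetric unimodal random variables. Such a sum is symmetric and unimodal. Its law is therefore a mixture of uniform laws on intervals $[-\rho,\rho]$, $\rho\ge0$. So H\"older's inequality and \eqref{B2} can be applied to a tree average just as to a product.

Consider a monomial of a regular term, with labels $\mu_1\ge\dots\ge\mu_n$.
\begin{itemize}
\item If $n=4$, apply \eqref{B2} to the factors $1,3$ and to the factors $2,4$.
\item If $n=5$, apply \eqref{B2} to the factors $1,5$, apply \eqref{B1} to the factor $2$, and apply \eqref{str} to the factors $3,4$.
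\item If $n\ge6$, apply \eqref{B1} to the factors $1,2$ and \eqref{str} to the factors $3,4,5,n$. The other factors are bounded.
\end{itemize}
The weight is $O(\mu_1^{1/2}\mu_n^{1/2})$, and $\mu_2\sim\mu_1\gtrsim1$. So in each case the $L^1L^1$ norm is at most a constant times
\[
\mu_1^{-1/2}c_{\mu_1}^2\,(\mu_n/\mu_3)^{1/8}\,d_{\mu_3}d_{\mu_n}.
\]
Summing over the labels between $\mu_n$ and $\mu_3$ costs a power of $\log(2\mu_3/\mu_n)$. Schur's test and \eqref{env} then give the bound $\delta^2c^2$.

For the term $g\sU^2$, \eqref{str} and Young's inequality show that the sequence $\mu^{1/8}\nm{h_\mu}_{L^4}$ has $\ell^2$ norm $O(\delta)$. Hence $\sum\mu^{1/2}\nm{H_\mu}_{L^2}^2\lec\delta^4$. With \eqref{B1} and \eqref{B2}, this gives $\|g^{1/2}\cM|U_\mu|\|_{L^2L^2}\lec\delta\mu^{-1/2}c_\mu$ for $\mu\ge\eta^{1/2}$. Summing in $\mu$ completes the proof of the first bound in \eqref{errors}.

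For \eqref{sing}, \eqref{B3} gives $\nm{|D|\chi(D)B_1}_{L^2L^2}\lec cd$. H\"older's inequality in time gives $\nm{B_2}_{L^2L^2}\lec\nm{\sU^2}_{L^2L^2}\lec\lambda^{1/8}cd$. The product is $\lambda^{1/8}c^2d^2=\delta^2d^4$, which proves the second bound.

\smallskip
{\sf Step 3. Waves of comparable frequencies.} We prove \eqref{pair} for $\mu\ge1$, which improves \eqref{B3}. Take two functions $a_1,a_2$, supported in any two windows at the same level, and index the objects of Theorem~\ref{laws} accordingly. Let
\[
\mathcal I(t)=\iint_{\al>\beta}\sE_1(\al)\sP_2(\beta)+\sE_2(\al)\sP_1(\beta)\,d\al\,d\beta=O(c^4).
\]
We differentiate using \eqref{cons}. The transport terms cancel, and we get
\[
\frac{d\mathcal I}{dt}=\int\sE_1\sJ_2+\sE_2\sJ_1-\sK_1\sP_2-\sK_2\sP_1\,d\al+O\Big(c^2\sum_j\nm{r_j}_{L^1}+c^2\sum_j\nm{\tilde r_j}_{L^1}\Big).
\]
From \eqref{uv},
\[
D_t^\flat|u|^2=2q+2\Im(F\bar u),\qquad D_t^\flat q=2|v|^2-e+\Re(v\bar F-G\bar u).
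\]
Writing $|Q|$ for the sum of the moduli of all the products $Q$, we obtain
\begin{multline*}
\tfrac12e_1|u_2|^2+\tfrac12e_2|u_1|^2-2p_1p_2\\
=|v_1\bar u_2-u_1\bar v_2|^2-\tfrac12D_t^\flat\big(q_1|u_2|^2+q_2|u_1|^2\big)+O(|Q|\sU^2).
\end{multline*}
The left side is $\fa$ times the integrand in $d\mathcal I/dt$, up to $O(|Q|\sU^2+\sU^6)$. We integrate in space and time, and use \eqref{divform} for the term with $D_t^\flat$. By part 1 of Theorem~\ref{laws}, \eqref{Ubounds} and \eqref{errors},
\[
\nm{v_1\bar u_2-u_1\bar v_2}_{L^2L^2}^2\lec c^4+c^2(\delta^2c^2+\delta^2d^4)+c^2d^4\lec\delta^2c^2d^2 .
\]
Since $\nm{h\sU^2}_{L^2L^2}\lec\delta cd$, \eqref{ubound} allows us to replace $u_j,v_j$ by their linear parts. Thus the expression of pattern $w\bar w$ with symbol $(\om_1-\om_2)a_1(\om_1)a_2(\om_2)$ has $L^2L^2$ norm $O(\delta cd)$.

Now let $B$ be a pair with label $1$. It has a real symbol $m(X;\om_1,\om_2)$. The symbols of $DB$ and $\Im B$ are $\fa^{-1}(\om_1^2-\om_2^2)m$ and $\frac1{2i}(m(\om_1,\om_2)-m(\om_2,\om_1))$. Both are $\om_1-\om_2$ times a smooth symbol. Separating variables proves \eqref{pair}.

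\smallskip
{\sf Step 4. A cancellation in the singular terms.} We claim that for real $\Phi(\al,t)$,
\begin{equation}\label{test}
\Big|\int_0^t\!\!\int\Phi\,r\Big|\lec\delta^2c^2\big(\nm\Phi_{L^\infty L^\infty}+\nm{\partial_\al\Phi}_{L^4L^\infty}\big).
\end{equation}
By \eqref{errors}, we need only consider the imaginary part of \eqref{sing}. We split $\chi$ into its odd and even parts. If $\chi$ is odd, then $|\xi\chi(\xi)|\lec\xi^2$, and we move one derivative onto $\Phi kB_2$. If $\chi$ is even, then $S=|D|\chi(D)$ preserves real functions, and
\[
\int\Phi k\Im(B_2SB_1)=\int\Phi k\,\Im B_2\,S\Re B_1+\int\Im B_1\,S(\Phi k\Re B_2).
\]
In both cases, with all norms in $L^2L^2$, the contribution is at most a constant times
\[
\big(\nm{\partial_\al B_1}+\nm{\Im B_1}\big)\big(\nm{\partial_\al(\Phi kB_2)}+\nm{\Phi\Im B_2}\big).
\]
We have $|B_2|\lec\sU^2$ and $|\partial_\al k(X)|\lec h$. So \eqref{pair} and \eqref{Ubounds} bound this by $c^2d^2$ times the norm of $\Phi$ in \eqref{test}. The claim follows.

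\smallskip
{\sf Step 5. Waves of separated frequencies.} We improve \eqref{B2} in the remaining case $\mu\ge1$, $\rho\le\mu^{-1/2}$. Expand $U_\lambda(\al)$ and $U_\mu(\beta)$ by \eqref{rep} at their respective levels. A window at level $\lambda$ is $\lambda^{1/2}$ times a window at level $1$. Since $|\al-\beta|\le1$, \eqref{close} shows that the only windows $I,I'$ that occur together satisfy $\om_I^2\ge1.009\,\om_{I'}^2$. For these,
\begin{equation}\label{gap}
|\om_{I'}|\le|\om_I|,\qquad|\om_I-\om_{I'}|\ge|\om_I|/250 .
\end{equation}

Fix such $I,I'$. Rescale $\lambda$ to $1$, and keep the names $\mu$ and $\rho$, so that now $\mu<1$. Objects at level $\mu$ carry a prime. Thus $w'$, $\sU'$, $\sP'$, $\sJ'$, $r'$ are the functions $w$, $\sU$, $\mu^{1/2}\sP$, $\sJ$, $\mu r$ of the solution rescaled to that level, evaluated at $(\mu\al,\mu^{1/2}t)$. The right side of \eqref{B2} is $\cN_0=c^2\mu^{-1/2}d_\mu^2$. By \eqref{Ubounds}, \eqref{errors} and $c_\mu\le\delta d_\mu$,
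\begin{equation}\label{primed}
\begin{gathered}
\nm{\sU'}_{L^4L^\infty}\lec\mu^{-1/8}d_\mu,\qquad\nm{h_\mu}_{L^4}\lec\delta\mu^{-1/8},\qquad\nm{\sP'}_{L^4L^\infty}\lec d_\mu^2,\\
\nm{\sP'}_{L^\infty L^1}+\nm{r'}_{L^1L^1}\lec\delta^2\mu^{-1/2}d_\mu^2 .
\end{gathered}
\end{equation}

Let $x$ be a primitive of $|Y|^{-2}$ in $\al$. Equations \eqref{ww} and \eqref{aux} give $(\cT+Db)|Y|^{-2}=-\sm|Y|^{-2}$. With \eqref{Bbound} this yields
\begin{equation}\label{drift}
|D_tx(\al)-D_tx(\beta)|\lec\Big|\int_\beta^\al|\sm|\Big|,\qquad|\sm|\lec\sum_\nu\nu^{1/2}\cM|U_\nu|^2 .
\end{equation}
Fix a smooth nondecreasing function $\Psi_0$ whose derivative has compact support and is at least $1$ on $[-4M^2,4M^2]$. Let $\Psi$ and $\varphi$ be the values of $\Psi_0$ and of $\rho^{-1}$ times its derivative at the point $(x(\al)-x(\beta))/\rho$. Then $\varphi\ge\rho^{-1}$ for $|\al-\beta|\le\rho$, and $\varphi=0$ unless $|\al-\beta|\lec\rho$. Define
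\[
d\pi=\frac{\varphi\,A_\flat(\al)}{\fa(\al)\,\fa'(\beta)}\,d\al\,d\beta\,dt,\qquad
\cN=\sup_{\nm a,\nm{a'}\le1}\int|w[a](\al)|^2\,|w'[a'](\beta)|^2\,d\pi<\infty,
\]
where $a$ and $a'$ belong to the two windows. It suffices to prove that $\cN\lec\delta^2\cN_0$.

Put $\tilde\sJ=\sJ+(b-b_\flat)\sP$, and define $\tilde\sJ'$ likewise. With these fluxes, both conservation laws have the same transport velocity $b$. In what follows, unprimed functions are evaluated at $\al$ and primed ones at $\beta$. We have
\begin{equation}\label{mor}
\begin{aligned}
\frac d{dt}\iint\Psi\,\sP\sP'={}&\iint\varphi\,\big(|Y(\beta)|^{-2}\sP\tilde\sJ'-|Y(\al)|^{-2}\tilde\sJ\sP'\big)\\
&+\iint\varphi\,\big(D_tx(\al)-D_tx(\beta)\big)\sP\sP'+\iint\Psi\,(r\sP'+\sP r').
\end{aligned}
\end{equation}
Integrate this in time. By \eqref{primed}, the left side and the term with $r'$ contribute $O(\delta^2\cN_0)$. So does the term with $r$: we apply \eqref{test} to $\Phi=\int\Psi\sP'\,d\beta$, which satisfies $|\Phi|\lec\nm{\sP'}_{L^1}$ and $|\partial_\al\Phi|\lec\nm{\sP'}_{L^\infty}$.

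We turn to the first term on the right. Let $\tilde a=(\om-\om_I)a/|I|$. Then $\nm{\tilde a}\le N_0+1$ and $w[\om a]=\om_Iw[a]+\eta|\om_I|w[\tilde a]$. By \eqref{ubound}, Lemma~\ref{lemA} and Young's inequality,
\begin{equation}\label{approx}
\Big|\frac{\fa\sP}{\om_I}-|w[a]|^2\Big|+\Big|2\tilde\sJ-|w[a]|^2\Big|\le2\eta\big(|w[a]|^2+|w[\tilde a]|^2\big)+C(h\sU)^2 .
\end{equation}
The same holds at level $\mu$. As $h\le h_\mu$, the contributions of the last term of \eqref{approx}, at either level, are bounded by a constant times
\[
\int(h_\mu\sU\sU')^2\,d\pi\lec\nm\sU_{L^\infty L^2}^2\nm{h_\mu}_{L^4}^2\nm{\sU'}_{L^4L^\infty}^2\lec\delta^2\cN_0 .
\]
By \eqref{close}, both $\fa|Y(\al)|^{-2}$ and $\fa'|Y(\beta)|^{-2}$ equal $A_\flat(\al)(1+O(\delta))$. So the time integral of the first term on the right of \eqref{mor} is
\[
\frac{\om_I-\om_{I'}}2\int|w[a]|^2|w'[a']|^2\,d\pi,
\]
with an error of at most $|\om_I|(C_*\eta+C\delta)\cN+C\delta^2\cN_0$. Here $C_*$ depends only on $N_0$.

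For the second term on the right of \eqref{mor}, we split the sum in \eqref{drift} at $\nu=\eta\mu$. The part with $\nu\ge\eta\mu$ has $L^1$ norm $O(\delta\mu^{-1/2})$. Since $|\om_{I'}|\sim\mu^{1/2}$, \eqref{approx} shows that it contributes $O(\delta\cN+\delta^2\cN_0)$. The integral between $\beta$ and $\al$ of the part with $\nu<\eta\mu$ is $O(\rho\,g(\al))$, for a suitable choice of the averages in $g$. By \eqref{errors}, it contributes at most $C\nm{g\sU^2}_{L^1L^1}\nm{\sP'}_{L^\infty L^1}\lec\delta^2\cN_0$.

We now use \eqref{gap} and take the supremum over $a,a'$. This gives
\[
\cN\le500(C_*\eta+C\delta)\cN+C\delta^2\cN_0 .
\]
For $\eta$ and then $\delta$ small, we get $\cN\lec\delta^2\cN_0$. Thus \eqref{B2} is improved.

\smallskip
{\sf Step 6. The energy estimate.} It remains to improve \eqref{B1} at the levels $\lambda\ge1$. Given $a$ with $\nm a\le1$, form $\sP$ from $|\om|^{-1/2}a$. By \eqref{test} with $\Phi=1$, the integral $\int\sP\,d\al$ changes by $O(\delta^2c^2)$.

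By \eqref{ubound}, $\pm\sP$ differs by $O(h\sU^2)$ from the real part of the expression of pattern $w\bar w$ with symbol $\fa^{-1}|\om_1/\om_2|^{1/2}a(\om_1)a(\om_2)$. The sign is that of $\om_I$. On $I\times I$, the function $|\om_1/\om_2|^{1/2}-1$ is a smooth multiple of $\Xi=\om_1^2-\om_2^2$. It therefore gives an $\al$-derivative plus $O(|\partial_\al X|\sU^2)$. Consequently
\[
\int\fa^{-1}|w[a]|^2\,d\al\,\Big|_{0}^{t}=O(\delta c^2).
\]
By the definition of the envelope, $\nm{w[a](0)}_{L^2}\le C(M,\eta)c$. From \eqref{rep} we obtain
\[
\nm{U_1(t)}_{L^2}\le\big(C(M,\eta)+C\delta^{1/2}\big)c,
\]
where $C(M,\eta)$ does not depend on $C_1$. Together with \eqref{low}, this improves \eqref{B1} if $C_1$ is large and $\delta$ is small. The proof of Proposition~\ref{apriori}, and hence of Theorem~\ref{main}, is complete. \qed

\appendix
\section{The proof of Lemma~\ref{lemA}}\label{app}

All norms here are in $L^\infty_\al$. Since $\bar Y$ has nonpositive frequencies, only the pieces $R_\nu$ with $\nu\gtrsim\mu$ contribute to $P_\mu\mathbb P_H(\bar YR)$. Hence $\nm{b_\mu}\lec\sum_{\nu\gtrsim\mu}\nu^{-1/2}\nm{U_\nu}$. From this and \eqref{Bbound},
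\begin{equation}\label{bbounds}
\mu^{1/2}\nm{b_{\ge\mu}}+\mu^{-1/2}\nm{Db_{<\mu}}+\mu^{-1/2}\nm{DR_{<\mu}}\lec h_\mu,\qquad\nm{A_\mu}\lec h_\mu^2 .
\end{equation}
This proves the first assertion of the lemma.

Let $S$ be $P_\mu$ or $\mu^{-1}DP_\mu$, and let $\cT_{<\mu}=i\partial_t+b_{<\mu}D$. By \eqref{ww},
\[
\cT_{<\mu}SR=A_{<\mu}SY+[S,A_{<\mu}]Y+S(A_{\ge\mu}Y)+[b_{<\mu},S]DR-S(b_{\ge\mu}DR).
\]
The second and third terms are $O(H_\mu)$, by \eqref{bbounds} and the boundedness of $Y$. In the fourth term only the frequencies $O(\mu)$ of $R$ contribute, and in $S(b_\nu DR)$ with $\nu\ge\mu$ only the frequencies $O(\nu)$. So the last two terms are $O(H_\mu)$ too. Replacing $b_{<\mu}$ by $b_{<\kappa}$, with $\kappa\ge\mu$, adds $O(h_\mu^2)$. Therefore
\begin{equation}\label{TR}
|\cT_{<\kappa}SR|\lec n_\mu:=\cM|U_\mu|+H_\mu\qquad(\kappa\ge\mu).
\end{equation}

The function $A_\flat-1$ is a sum of terms $\cB(R_\mu,\bar R_\nu)$ with $\nu\le\mu<\eta$, and of their conjugates. If $\nu\le\mu/2$, such a term equals $R_\mu\overline{DR_\nu}$, and by \eqref{TR} its image under $\cT_\flat$ is $O(\nu^{1/2}n_\mu n_\nu)$.

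If $\nu>\mu/2$, there are two products of this kind and one term $S_1f$, where $f=R_\mu\bar R_\nu$ and $S_1=|D|\chi(D/\mu)$. We write
\[
\cT_\flat S_1f=S_1\cT_{<\mu}f+[b_{<\mu}D,S_1]f+(b_\flat-b_{<\mu})DS_1f .
\]
The kernel $K$ of $S_1$ satisfies $|K|+(|y|+\mu^{-1})|\partial_yK|\lec\mu^2\langle\mu y\rangle^{-2}$. By \eqref{TR}, the first term is $O(\mu^{1/2}\cM(n_\mu n_\nu))$. By the second line of \eqref{comm} and by \eqref{bbounds}, the other two terms are bounded by a constant times
\[
\mu^{3/2}h_\mu\cM|f|\lec\mu^{1/2}H_\mu\cM|U_\mu| .
\]
Finally, $\nu^{1/2}n_\mu n_\nu\le(\nu/\mu)^{1/4}(\mu^{1/2}n_\mu^2+\nu^{1/2}n_\nu^2)$. Summing over $\nu\le\mu<\eta$ gives $|\cT_\flat A_\flat|\lec g$. \qed

\end{document}
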